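\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\wc}{\check{\mathbf{w}}}
\newcommand{\Gm}{G_{\max}}
\newcommand{\Gc}{\check{G}}
\newcommand{\Gcm}{\check{G}_{\max}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{mconj}{Conjecture}
\newtheorem{mcor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
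\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title[Mirror symmetry for non-maximal groups]{Landau--Ginzburg mirror symmetry for non-maximal symmetry groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we study closed-string Berglund--H\"ubsch--Henningson mirror symmetry for arbitrary admissible groups. For invertible polynomials in any number of variables, with no chain variable of weight $1/2$, we identify the FJRW quantum connection along the untwisted directions with the Gauss--Manin connection of the mirror orbifold. This includes all broad sectors. For curve singularities we prove mirror symmetry in all directions and all genera. There the B--model is the Saito--Givental theory of the crepant resolution of the mirror orbifold, and the twisted broad directions are mirror to deformations of the resolution.
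\end{abstract}
\maketitle

\section{Introduction}
A quasi-homogeneous polynomial with an isolated singularity and a group of diagonal symmetries has two closed-string theories. The A--model is the cohomological field theory (CohFT) of Fan, Jarvis, Ruan and Witten \cite{FJR}. The B--model, when the group is trivial, is built from Saito's primitive forms \cite{Saito} by Givental's formula \cite{Givental}. Mirror symmetry predicts that transposing an invertible polynomial exchanges the two. This is known when the A--model has maximal symmetry. Our subject is what happens for smaller groups.

Let $\w=\sum_{i=1}^n\prod_{j=1}^n x_j^{a_{ij}}$ be invertible, that is, a sum of Fermat, chain and loop polynomials in disjoint variables, with all $a_{ii}\geq2$. Let $\wc$ be the polynomial with the transposed exponent matrix. Throughout, we assume that
\begin{equation}\label{star}
\text{no variable of a chain summand of $\w$ has weight $1/2$.}\tag{$*$}
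\end{equation}
Write $\Gm$ and $\Gcm$ for the finite groups of diagonal symmetries of $\w$ and $\wc$. Let $J=(e^{2\pi iq_1},\dots,e^{2\pi iq_n})\in\Gm$, where the $q_j$ are the weights of $\w$. There is a canonical identification $\Gcm=\Hom(\Gm,\C^*)$, under which $g(J)=\det g$. A subgroup $G\subseteq\Gm$ is \emph{admissible} if it contains $J$. Its dual group \cite{BH,Krawitz} is
\[
\Gc=\Hom(\Gm/G,\C^*)\subseteq\Gcm\cap\SL(n,\C).
\]
The group $\Gm$ acts on the FJRW state space $H_G$ of $(\w,G)$. We call its invariant vectors \emph{untwisted}, and the eigenvectors with non-trivial character \emph{twisted}. Twisted states are always broad, and the usual tools for computing FJRW invariants do not apply to them. We formulate the mirror symmetry prediction in two parts.

\begin{mconj}[cf. \cite{Krawitz,ChiodoRuan,CIR,HLSW}]\label{Conj}
Let $\w$ be invertible and $G$ admissible.
\begin{enumerate}[(i)]
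\item Along the untwisted directions, the quantum connection on the whole of $H_G$ is isomorphic to the Gauss--Manin connection of the orbifold $(\wc,\Gc)$.
\item The FJRW theory of $(\w,G)$ is isomorphic, in all genera, to a Saito--Givental theory of $(\wc,\Gc)$.
\end{enumerate}
\end{mconj}

Krawitz \cite{Krawitz} matched the state spaces for all $G$. For $G=\Gm$, the conjecture was proved under \eqref{star} by He, Li, Shen and Webb \cite{HLSW}, and \eqref{star} was removed for the algebraic version of the theory in \cite{HPSV}. Gu\'er\'e \cite{Guere} had earlier treated chain polynomials in genus zero. For smaller groups, the genus zero mirror theorems of \cite{CIR,LPS} concern narrow sectors. Theories with twisted states have been determined in special cases, such as simple singularities \cite{FJR,FFJMR} and one simple elliptic singularity \cite{BasalaevPriddis}. Francis, He and Shen \cite{FHS} proved semisimplicity for almost all Brieskorn--Pham curve singularities with $G=\langle J\rangle$. In (ii), finding the B--model is part of the problem. Tu \cite{Tu} has given a categorical construction in genus zero, and Basalaev and Takahashi \cite{BT} an axiomatic one for cusp polynomials.

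To state our first result, choose a monomial basis $\{\phi_a\}$ of $\Jac(\wc)$, and let
\[
F=\wc+\sum_a s_a\phi_a
\]
be the unfolding over $M=\operatorname{Spf}\C[[s]]$. The mirror map of \cite{HLSW} identifies the fixed locus $M^{\Gc}$ with the formal neighbourhood of the origin in the untwisted part of $H_G$. For $g\in\Gc$, let $\BB_g$ be the Brieskorn lattice of the restriction of $F$ to $\Fix(g)\subseteq\C^n$.

\begin{mthm}\label{ThmConnection}
Conjecture \ref{Conj}(i) holds for every invertible polynomial satisfying \eqref{star} and every admissible group. More precisely, there is an isomorphism
\[
H_G\otimes\OO_{M^{\Gc}}[[z]]\simeq\bigoplus_{g\in\Gc}\big(\BB_g|_{M^{\Gc}}\big)^{\Gc}
\]
which identifies the quantum connection with the Gauss--Manin connection and preserves the gradings. It identifies the pairings up to a non-zero constant on each summand. At $s=0$ it takes $H_G$ to the span of the invariant forms in a monomial basis.
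\end{mthm}

Genus zero two-point descendant functions are determined by the fundamental solution of the quantum connection. Theorem \ref{ThmConnection} therefore computes every genus zero invariant with two arbitrary descendant insertions and any number of untwisted primary insertions.

Restricting to curves, suppose that $\ell=[\Gm:G]\geq2$. Then \eqref{star} is automatic, and $\C^2/\Gc$ is the $A_{\ell-1}$ singularity $uv=w^\ell$. Futaki and Ueda \cite{FutakiUeda} proposed replacing this orbifold by its crepant resolution $\Xt$ in homological mirror symmetry. Habermann \cite{Habermann} proved their conjecture. His key observation is that the resonant Morsification $\wc-\eps xy$ of \cite{HabermannSmith} is $\Gc$-invariant and pulls back to a Morse function on $\Xt$. The maximally graded calculation can then be reused, with $\ell-1$ new parameters carried by the exceptional curves. He also points out that no closed-string counterpart was available. We show that the same construction supplies one. In \cite{Habermann} the new parameters form a B--field. For us $\Xt$ is on the B--side, and they deform its complex structure to the resolutions $Y_r$ of the surfaces
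\[
uv=(w-r_1)\cdots(w-r_\ell),\qquad r_1+\dots+r_\ell=0.
\]

\begin{mthm}\label{ThmCurves}
Conjecture \ref{Conj}(ii) holds for every invertible curve singularity and every admissible group of index $\ell\geq2$. More precisely, let $\Ft:\Xt\to\C$ be the pullback of the resonant Morsification, and let $\tau\in H_G$ be the corresponding untwisted state.
\begin{enumerate}[(i)]
\item The FJRW theory of $(\w,G)$, shifted to $\tau$, is isomorphic to the Saito--Givental theory of $(\Xt,\Ft)$.
\item Its Frobenius manifold is the base of the unfolding of $(\Xt,\Ft)$ by the surfaces $Y_r$ and the invariant monomials $\phi_a$. Where only parameters of positive weight are non-zero, the primitive form is a constant multiple of $\dd u\wedge\dd w/u$. This locus contains all the directions $r_i$.
\end{enumerate}
\end{mthm}

The shift is a finite sum and is undone by shifting by $-\tau$, so the theorem determines all FJRW classes of $(\w,G)$. It also applies beyond invertible polynomials.

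\begin{mcor}\label{Cor}
The FJRW theory of any non-degenerate quasi-homogeneous polynomial in two variables, with any admissible group, is a shift of the Saito--Givental theory of a function on the resolution of an $A_{\ell-1}$ singularity, for some $\ell\geq1$.
\end{mcor}

\begin{ex}
For $\w=x^p+y^p$ with $p\geq3$ and $G=\langle J\rangle$, we have $\ell=p$. The state space has dimension $2p-2$, and $p-1$ of its basis vectors are broad. The mirror is $u+v-w$ on the resolution of $uv=w^p$. The $J$-function in all the broad directions is given by the periods of $e^{(u+v-w)/z}\,\dd u\wedge\dd w/u$ on $Y_r$.
\end{ex}

\begin{rmk}
In three or more variables, we make no claim about higher genus, or about correlators with more than two twisted insertions.
\end{rmk}

\subsection{Strategy of proof}
Following \cite{Habermann}, we deform the maximally graded mirror in invariant directions only, so that an element $g\in\Gc$ matters only at the critical points which it fixes. We never compute a twisted correlator directly. Instead, we show that the states of character $g$ form a module supported on the critical points in $\Fix(g)$. This uses associativity in an auxiliary theory for $\w\boxplus\w$. A count of dimensions shows that the module is a line bundle on a smooth Lagrangian, and a connection with this semiclassical limit is unique. This proves Theorem \ref{ThmConnection}.

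For curves, the only fixed critical point is the origin. At the resonant Morsification, the twisted states split its idempotent into $\ell$ pieces, which we match with the $\ell$ critical points on the exceptional locus of $\Xt$. Teleman's theorem then gives all genera.

\subsection{Structure of the paper}
We study the B--model in Section \ref{SecB} and the A--model in Section \ref{SecA}, which ends with the proof of Theorem \ref{ThmConnection}. Section \ref{SecCurves} proves the first part of Theorem \ref{ThmCurves}, as well as Corollary \ref{Cor}. Section \ref{SecDef} treats deformations of the resolution and completes the proof.

\section{The B-model}\label{SecB}
\subsection{Brieskorn lattices of the fixed loci}
Let $\OO=\C[[s_1,\dots,s_m]]$. A \emph{$z$-connection} over $\OO$ is a free $\OO[[z]]$-module $\mathcal E$ of finite rank with commuting $\C[[z]]$-linear operators $D_a=z\nabla_a$ such that $[D_a,f]=z\,\partial_af$ for $f\in\OO$. The quotient $\mathcal E/z\mathcal E$ is a module over the ring $\OO[\xi_1,\dots,\xi_m]$ of functions on the cotangent bundle, with $\xi_a$ acting by $D_a$.

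Suppose that $V$ is a subspace of $\mathcal E|_{s=0}$ with $\mathcal E|_{s=0}=V[[z]]$. Each $v\in V$ extends to a unique section of $\mathcal E$ whose iterated covariant derivatives of positive order at $s=0$ all lie in $z^{-1}V[z^{-1}]$. Indeed, adding $s^Ie$ to a section changes its $I$-th derivative at the origin by $I!\,e(0)$ and changes no other derivative of order at most $|I|$, so one solves order by order. We call these sections \emph{$V$-normalised}.

Give $\wc$ and $z$ weight $1$, and give $s_a$ weight $1-\wt\phi_a$. Let $\Gcm$ act on the $s_a$ so that $F$ is invariant. For $g\in\Gcm$, let $\OO_g$ be the coordinate ring of the fixed locus $M^g$. Let $y_1,\dots,y_{n_g}$ be the coordinates on $\Fix(g)$, and let $\wc_g$ and $F_g$ be the restrictions of $\wc$ and $F|_{M^g}$ to $\Fix(g)$. The polynomial $\wc_g$ has an isolated singularity. Its Brieskorn lattice over $M^g$ is
\[
\BB_g=\Omega^{n_g}[[s,z]]\big/(z\dd+\dd F_g\wedge)\,\Omega^{n_g-1}[[s,z]],
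\]
where $\Omega^\bullet$ denotes formal differential forms on $\Fix(g)$. It is a $z$-connection of rank $\dim\Jac(\wc_g)$, with $D_a=z\partial_a+\phi_a$, and
\[
\BB_g/z\BB_g=\Jac(F_g)\,\dd y,\qquad \Jac(F_g)=\OO_g[[y]]/(\partial_yF_g).
\]
It carries an action of $\Gcm$ and the grading $\wt-n_g/2$. The higher residue pairing $K$ between $\BB_g$ and $\BB_{g^{-1}}$ is perfect, flat and homogeneous, and it is sesquilinear for $z\mapsto-z$ \cite{Saito,LLS}. If $n_g=0$, then $\BB_g=\OO_g[[z]]$ and $D_a=z\partial_a+\phi_a(0)$.

\begin{lem}\label{LemSmooth}
The ring $\Jac(F_g)$ is regular and local. The functions $\xi_a=\phi_a$ embed its spectrum as a Lagrangian in $T^*M^g$.
\end{lem}
\begin{proof}
Restriction $\Jac(\wc)\to\Jac(\wc_g)$ is onto and kills the monomials which are not $g$-invariant. The $g$-invariant $\phi_a$ therefore span $\Jac(\wc_g)$. By Nakayama's lemma they span $\Jac(F_g)$ over $\OO_g$, which gives the embedding.

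Suppose that $\sum_i c_i\,\partial_{y_i}F_g$ has vanishing differential at $y=s=0$. Then the tangent vector $\sum_i c_i\partial_{y_i}|_0$ kills each $\phi_a$ and the Jacobian ideal of $\wc_g$. It thus kills all functions, and $c=0$. Hence the critical locus is smooth of dimension $\dim M^g$. It is Lagrangian because $\sum_a\xi_a\,\dd s_a$ restricts to $\dd F_g$.
\end{proof}

\subsection{Rigidity}
The next lemma is a formal version of the local uniqueness of simple holonomic modules; cf. \cite{DS}.

\begin{lem}\label{LemRigid}
Let $C$ be a smooth Lagrangian in the cotangent bundle of $\operatorname{Spf}\OO$, whose coordinate ring $\OO_C$ is local and finite over $\OO$. Let $\mathcal E$ and $\mathcal E'$ be $z$-connections whose reductions modulo $z$ are both isomorphic to $\OO_C$. Then the morphisms $\mathcal E\to\mathcal E'$ form a free $\C[[z]]$-module of rank one, generated by an isomorphism.
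\end{lem}
\begin{proof}
After subtracting constants from the $D_a$, the closed point of $C$ is $s=\xi=0$. A Lagrangian subspace is transverse to some coordinate Lagrangian. There is therefore a set $I$ of indices such that the $\xi_a$ for $a\in I$ and the $s_a$ for $a\notin I$ are coordinates on $C$. Define
\[
(P_a,Q_a)=(D_a,-s_a)\ \text{ for }a\in I,\qquad (P_a,Q_a)=(s_a,D_a)\ \text{ for }a\notin I.
\]
The $P_a$ commute, the $Q_a$ commute, and $[Q_a,P_b]=z\delta_{ab}$. The $P_a$ preserve the $(s,z)$-adic filtration and are nilpotent modulo $(s,z)$, so $\mathcal E$ is a module over $\C[[P,z]]$. It is complete, has no $z$-torsion, and is free of rank one modulo $z$. It is therefore free of rank one.

Choose a generator $e$ and write $Q_ae=A_a(P,z)e$, so that $Q_a(fe)=(z\partial_af+A_af)e$. Since the $Q_a$ commute, $A_a=\partial_aS$ for a series $S=S_0(P)+zS_1(P,z)$ vanishing at $P=0$. The term $S_0$ is determined by $C$. Replacing $e$ by $\exp(-S_1)e$ gives $A_a=\partial_aS_0$. The same normal form holds for $\mathcal E'$. In these normal forms, a morphism is multiplication by a series $f(P,z)$ with $\partial_af=0$ for all $a$.
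\end{proof}

\subsection{Morse functions and Givental's formula}\label{SubsecGivental}
Let $Y$ be a smooth surface with a volume form $\Omega$, and let $f$ be a function with finitely many critical points, all non-degenerate. The formal Brieskorn lattice is the sum of the local ones,
\[
\BB(f)=\bigoplus_p\C[[z]]\,e_p,\qquad e_p=\dd\alpha\wedge\dd\beta\quad\text{where } f=f(p)+\alpha\beta\text{ near }p.
\]
The $e_p$ are orthonormal for $K$, suitably normalised. The operator $\nabla_{z\partial_z}=z\partial_z-f/z$ acts by $\nabla_{z\partial_z}e_p=(1-f(p)/z)e_p$.

Let $V\subseteq\BB(f)$ satisfy $\BB(f)=V[[z]]$. Dividing by $\Omega$ modulo $z$ identifies $V$ with the algebra of functions on the critical set. Let $U$ be multiplication by $f$ in this algebra. We call $V$ a \emph{good basis} if $K(V,V)\subseteq\C$, if
\[
\nabla_{z\partial_z}|_V=1+\mu-U/z
\]
for an endomorphism $\mu$ of $V$, and if $\Omega\in V$ is an eigenvector of $\mu$. In this case $V$ is a Frobenius algebra.

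Let $T(z)=\mathrm{Id}+O(z)$ be the matrix expressing $V$ in terms of the $e_p$. Its entries are the stationary phase expansions of the integrals of $e^{f/z}\omega$, for $\omega\in V$. Comparing the two formulae for $\nabla_{z\partial_z}$ gives $z\partial_zT=T\mu+[U,T]/z$. Consequently $R(z)=T(-z)^{-1}$ satisfies
\begin{equation}\label{Rmatrix}
[R_{k+1},U]=(k+\mu)R_k,\qquad R_0=\mathrm{Id}.
\end{equation}
The \emph{Saito--Givental theory} of $(Y,f,V,\Omega)$ is the CohFT obtained by acting with $R$ on the topological field theory of $V$ \cite{Givental}. Given an unfolding on which the critical values are coordinates, the $V$-normalised section through $\Omega$ is a primitive form \cite{Saito,LLS}. The associated Frobenius manifold is the genus zero part of this CohFT.

\begin{thm}[Teleman \cite{Teleman}; see also \cite{PPZ}]\label{ThmTeleman}
Consider a homogeneous CohFT with unit whose Frobenius algebra is semisimple. Let $\mu$ be its grading operator, and let $U$ be multiplication by its Euler vector. Then the CohFT is obtained from its topological field theory by the action of the unique solution of \eqref{Rmatrix}.
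\end{thm}

We will need this when $U$ has repeated eigenvalues, so we recall why uniqueness persists. The equation for $k=0$ shows that the diagonal blocks of $\mu$, with respect to the eigenspaces of $U$, vanish. The equation for $k-1$ determines the off-diagonal blocks of $R_k$. The equation for $k\geq1$ then determines its diagonal blocks.

\section{The A-model}\label{SecA}
\subsection{Recollections on FJRW theory}
For $\gamma\in\Gm$, let $\w_\gamma$ be the restriction of $\w$ to $\Fix(\gamma)$, and let $\dd x_\gamma$ be the coordinate volume form there. Decompose the \emph{sector} of $\gamma$ according to the characters of $\Gm$:
\[
\Jac(\w_\gamma)\,\dd x_\gamma=\bigoplus_{g\in\Gcm}\HH_{\gamma,g}.
\]
The sector is narrow if $\Fix(\gamma)=0$, and broad otherwise. Since $\gamma$ acts trivially on its own sector,
\begin{equation}\label{selfinv}
\HH_{\gamma,g}\neq0\quad\Longrightarrow\quad g(\gamma)=1.
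\end{equation}
The state space is $H_G=\bigoplus_{\gamma\in G,\,g\in\Gc}\HH_{\gamma,g}$. If $\gamma=(e^{2\pi i\theta_j})_j$ with $0\leq\theta_j<1$, then the grading operator acts on its sector by
\[
\mu(\gamma)=\sum_j\theta_j+\tfrac12\dim\Fix(\gamma)-\tfrac n2.
\]

Write $\Lambda^G_k$ for the genus zero classes with $k$ marked points. We use the following properties of the theory \cite[Sections 2 and 4]{FJR}.
\begin{enumerate}[({A}1)]
\item It is a homogeneous CohFT, with unit in the sector $J$. Its pairing matches $\HH_{\gamma,g}$ with $\HH_{\gamma^{-1},g^{-1}}$.
\item \emph{Selection rule.} The class $\Lambda^G_k$ vanishes on states in sectors $\gamma_1,\dots,\gamma_k$ unless $\gamma_1\cdots\gamma_k=J^{k-2}$.
\item \emph{Invariance.} The class $\Lambda^G_k$ vanishes on states with characters $g_1,\dots,g_k$ unless $g_1\cdots g_k=1$.
\item \emph{Change of group.} If $G\subseteq G'$, then $\Lambda^G_k=\Lambda^{G'}_k$ on states in $H_G\cap H_{G'}$.
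\item \emph{Sums.} The theory of $(\w\boxplus\w',G\times G')$ is the tensor product of the theories of $(\w,G)$ and $(\w',G')$.
\item The theory is unchanged by deformations of $\w$ through non-degenerate $G$-invariant polynomials with the same weights.
\end{enumerate}
Property (A4) is built into the construction. The virtual cycle for a subgroup is pulled back from the one for $\Gm$. In genus zero the forgetful map is a bijection on geometric points, and the classes are normalised by the degree of the map to $\overline{\mathcal M}_{0,k}$. By (A5) and \cite{Kaufmann}, the quantum product for a sum at a point $\tau\otimes1+1\otimes\tau'$ is the tensor product of the quantum products $\star_\tau$ and $\star_{\tau'}$.

The quantum connection is the $z$-connection on $H_G\otimes\C[[t,z]]$ with $D_a=z\partial_{t_a}+\partial_{t_a}\star$. Its constant sections are $H_G$-normalised, because their covariant derivatives involve only negative powers of $z$.

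\subsection{The state spaces and the maximal group}
We rely on two known results. The first is Krawitz's mirror theorem, in the form which keeps track of both sectors and characters. Here we regard $\gamma\in\Gm$ as a character of $\Gcm$.

\begin{thm}[\cite{Krawitz}; see also \cite{Borisov}]\label{ThmKrawitz}
Let $g\in\Gcm\cap\SL(n,\C)$ and $\gamma\in\Gm$. The $\gamma$-isotypic part of $\Jac(\wc_g)\,\dd y$ has the same dimension as $\HH_{\gamma,g}$, and all its elements have weight $\mu(\gamma)+n_g/2$.
\end{thm}

In particular, the $\gamma$-isotypic part of $\BB_g|_{s=0}$ is freely generated over $\C[[z]]$ by its elements of lowest weight. We write $V_g$ for the sum of these lowest weight spaces. It is the span of the forms in any monomial basis, and it is the only complement to $z\BB_g|_{s=0}$ which is both graded and $\Gcm$-invariant (cf. \cite{Tu}).

\begin{thm}[\cite{HLSW}]\label{ThmHLSW}
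Let $\zeta$ be the $V_1$-normalised section of $\BB_1$ through a suitable constant multiple of $\dd x_1\wedge\dots\wedge\dd x_n$. The Frobenius structure which $\zeta$ defines on $M$ is isomorphic to that of $(\w,\Gm)$, and the two theories agree in all genera. A monomial $\phi$ corresponds to a state in the sector $\gamma$, where $\gamma$ is the character of $\phi\,\dd x_1\wedge\dots\wedge\dd x_n$.
\end{thm}

We use this to identify $H_{\Gm}\otimes\OO_M$, with its quantum product, with $\Jac(F)$. Under this identification, $g\in\Gcm\cap\SL(n,\C)$ acts on the sector $\gamma$ by $g(\gamma)$. The locus $M^g$ is spanned by the sectors in $G_g:=\ker g$.

\subsection{The support of the twisted states}
Fix $g\in\Gcm\cap\SL(n,\C)$. The group $G_g$ is admissible, with dual group $\langle g\rangle$. By \eqref{selfinv}, the $g$-isotypic part of $H_{G_g}$ is
\[
N_g=\bigoplus_{\gamma\in\Gm}\HH_{\gamma,g}.
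\]
Let $\tau$ be the universal formal point of $M^g$. By (A3) and (A4), the untwisted part of $H_{G_g}\otimes\OO_g$ is a subalgebra for $\star_\tau$. It is the ring $\mathcal A^g$ of $g$-invariants in $\mathcal A=\Jac(F)|_{M^g}$. By (A3), $N_g\otimes\OO_g$ is a module over $\mathcal A^g$.

\begin{prop}\label{PropSupport}
The action of $\mathcal A^g$ on $N_g\otimes\OO_g$ factors through the restriction map $\mathcal A^g\to\Jac(F_g)$.
\end{prop}
\begin{proof}
The ring $\Jac(F_g)$ is the quotient of $\mathcal A$ by the coordinates which $g$ moves. Equivalently, it is the quotient by all eigenvectors of $g$ with non-trivial eigenvalue. The kernel of $\mathcal A^g\to\Jac(F_g)$ is therefore spanned by the products $f=\phi\star\psi$, where $\phi,\psi\in\mathcal A$ have eigenvalues $\chi\neq1$ and $\chi^{-1}$. We must show that $f\star\nu=0$ for all $\nu\in N_g$.

The states $\phi$ and $\psi$ do not belong to $H_{G_g}$, so they cannot be multiplied with $\nu$. To get around this, consider $\w\boxplus\w$ with the admissible group
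\[
G'=\{(\gamma,\gamma')\in\Gm\times\Gm : g(\gamma)g(\gamma')=1\}.
\]
Its state space contains $\phi\otimes\psi$, $\psi\otimes\phi$ and $\nu\otimes\nu$. We compute three quantum products at the point $\tau\otimes1+1\otimes\tau$.

Firstly, by (A3), the product of $\psi\otimes\phi$ and $\phi\otimes\psi$ only involves untwisted states. By (A4), it may be computed for the group $\Gm\times\Gm$, and so
\[
(\psi\otimes\phi)\star(\phi\otimes\psi)=f\otimes f.
\]

Secondly, by (A3), the product of $f\otimes f$ and $\nu\otimes\nu$ only pairs with states in $N_{g^{-1}}\otimes N_{g^{-1}}$. All the states involved belong to the theory for $G_g\times G_g\subseteq G'$. Hence
\[
(f\otimes f)\star(\nu\otimes\nu)=\pm(f\star\nu)\otimes(f\star\nu).
\]

Thirdly, the product of $\phi\otimes\psi$ and $\nu\otimes\nu$ also only pairs with states in $N_{g^{-1}}\otimes N_{g^{-1}}$. In any correlator which contributes to it, look at the first components of the sectors. That of $\phi\otimes\psi$ is sent to $\chi$ by $g$. All the others lie in $\ker g$, by \eqref{selfinv} and the choice of $\tau$. Since $g(J)=1$ and $\chi\neq1$, the selection rule gives
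\[
(\phi\otimes\psi)\star(\nu\otimes\nu)=0.
\]

Associativity now implies that $(f\star\nu)\otimes(f\star\nu)=0$ in $N_g\otimes N_g\otimes\OO_g$. As $\OO_g$ is a domain, $f\star\nu=0$.
\end{proof}

\begin{prop}\label{PropRankOne}
The $\Jac(F_g)$-module $N_g\otimes\OO_g$ is free of rank one.
\end{prop}
\begin{proof}
The module is free over $\OO_g$, and $\Jac(F_g)$ is finite and free over $\OO_g$. It is therefore a maximal Cohen--Macaulay module over $\Jac(F_g)$. By Lemma \ref{LemSmooth} this ring is regular, so the module is free. Its rank is one because $\dim N_g=\dim\Jac(\wc_g)$, by Theorem \ref{ThmKrawitz}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{ThmConnection}}
The quantum connection restricts to a $z$-connection $\mathcal N_g=N_g\otimes\OO_g[[z]]$ over $M^g$. Modulo $z$, the operator $z\nabla_{\partial/\partial s_a}$ acts on it as $\phi_a$. By Proposition \ref{PropRankOne} and Lemmas \ref{LemSmooth} and \ref{LemRigid}, there is an isomorphism of $z$-connections
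\[
\Phi_g:\mathcal N_g\longrightarrow\BB_g,
\]
unique up to a unit of $\C[[z]]$. For $g=1$ we take the isomorphism $v\mapsto z\nabla_v\zeta$.

Let $h\in\Gcm$ act on the sector $\gamma$ by $h(\gamma)$. By (A1) and (A2), the connection $\mathcal N_g$ is graded and $\Gcm$-equivariant, as is $\BB_g$. The module of morphisms between them inherits both structures. Its grading operator has the form $z\partial_z+c(z)$, and so it has a homogeneous generator, unique up to a scalar. Choose this generator as $\Phi_g$. It is then also an eigenvector of $\Gcm$.

At $s=z=0$, both sides are free of rank one over $\Jac(\wc_g)$. Their generators are, up to scale, their only elements of lowest degree. By Theorem \ref{ThmKrawitz}, these generators have the same degree and the same character. Thus $\Phi_g$ preserves the gradings and is $\Gcm$-equivariant. It follows that $\Phi_g(N_g)=V_g$ at $s=0$, and hence that $\Phi_g$ takes constant sections to $V_g$-normalised sections.

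On either side, the pairing is a homogeneous isomorphism from the $z$-connection for $g$ to the dual of the one for $g^{-1}$, with $z$ replaced by $-z$. By Lemma \ref{LemRigid} the two pairings differ by a unit of $\C[[z]]$. By homogeneity this unit is constant.

Finally, let $G$ be admissible and $g\in\Gc$, so that $G\subseteq G_g$. The $g$-isotypic part of $H_G$ is the sum of the sectors of $N_g$ which lie in $G$, that is, $N_g^{\Gc}$. By (A4), its quantum connection over $M^{\Gc}$ is the restriction of that of $\mathcal N_g$. Restricting the $\Phi_g$ to $M^{\Gc}$, taking invariants and summing over $g\in\Gc$ proves the theorem.\qed

\section{Curve singularities}\label{SecCurves}
From now on $n=2$ and $\ell=[\Gm:G]\geq2$. The group $\Gc$ consists of the $\ell$-th roots of unity, acting by $g\cdot(x,y)=(gx,g^{-1}y)$. Up to interchanging the variables, $\wc$ is one of
\[
x^p+y^q,\qquad x^p+xy^q,\qquad x^py+xy^q,
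\]
with $\ell$ dividing $\gcd(p,q)$, $\gcd(p,q-1)$ or $\gcd(p-1,q-1)$, respectively.

\subsection{The resonant Morsification}
Let $F_\eps=\wc-\eps xy$. This is $\Gc$-invariant, and it is Morse for $\eps\neq0$, with a critical point of value zero at the origin \cite{HabermannSmith,Habermann}. We include $xy$ among the $\phi_a$. This is possible except when $\wc=x^2+y^q$. In that case we take $F_\eps=\wc-\eps y^2$ if $q>2$, and $F_\eps=\wc$ if $q=2$; these have the same properties. In every case the parameter $\eps$, if present, has positive weight.

A homogeneous power series in $\eps$ and $z$ is a polynomial. The flat coordinates, the quantum product and the $V_1$-normalised sections are therefore polynomial along the line $F_\eps$, and we may set $\eps=1$. Let $\tau\in H_G$ be the resulting point. It is a sum of states whose coordinates have positive weight, so the shifted classes
\[
\Lambda^\tau(\alpha_1,\dots,\alpha_k)=\sum_{m\geq0}\frac1{m!}\,(p_m)_*\Lambda(\alpha_1,\dots,\alpha_k,\tau,\dots,\tau)
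\]
are finite sums in every genus. Here $p_m$ forgets the last $m$ points. They form a homogeneous CohFT, whose shift by $-\tau$ is $\Lambda$.

Let $\Omega$ be the multiple of $\dd x\wedge\dd y$ in Theorem \ref{ThmHLSW}, and let $V_\eps$ be the span of the $V_1$-normalised sections along the line. The derivatives of $\Omega$ along the line have weight less than $\wt\Omega$, which is the lowest weight in $V_1$. They therefore lie in $z^{-1}V_1[z^{-1}]$ at the origin, and so $\zeta=\Omega$ on the line. To avoid confusion with $V_1$, we write $f$ and $V^f$ for $F_\eps$ and $V_\eps$ at $\eps=1$. By Saito's theory, $V^f$ is a $\Gc$-invariant good basis for $(\C^2,f,\Omega)$. By Theorem \ref{ThmHLSW} and (A4), the untwisted part of $H_G$ at $\tau$ is $(V^f)^{\Gc}\simeq\Jac(f)^{\Gc}$. This identification preserves the product, the pairing and $\mu$, and the Euler vector is the class of $f$.

\begin{prop}\label{PropAlgebra}
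Let $b_1\in\Jac(f)^{\Gc}$ be the idempotent supported at the origin. There are vectors $b_g$ of character $g$, for $g\in\Gc\setminus\{1\}$, such that
\[
H_G=\Jac(f)^{\Gc}\oplus\bigoplus_{g\neq1}\C\,b_g,
\]
and such that, for all $g,h\in\Gc$ and $\phi\in\Jac(f)^{\Gc}$,
\[
\phi\star_\tau b_g=\phi(0)\,b_g,\qquad b_g\star_\tau b_h=b_{gh}.
\]
Moreover, $\mu(b_g)=0$ for $g\neq1$.
\end{prop}
\begin{proof}
If $g\neq1$, then $\Fix(g)=0$. By Theorem \ref{ThmConnection}, the $g$-isotypic part of $H_G$ is one-dimensional, $\mu$ vanishes on it, and functions act on it through their value at the origin. Hence $b_1\star H_G$ is a commutative $\Gc$-graded algebra with one-dimensional components and unit $b_1$. The pairing between the components $g$ and $g^{-1}$ is non-zero, so their product is non-zero. Every non-zero homogeneous element is therefore invertible. Choose an element whose degree generates $\Gc$, scale it so that its $\ell$-th power is $b_1$, and take the $b_g$ to be its powers.
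\end{proof}

\subsection{The crepant resolution}
Put $u=x^\ell$, $v=y^\ell$ and $w=xy$. The crepant resolution $\Xt$ of $\C^2/\Gc$ is covered by $\ell$ copies of $\C^2$, with coordinates
\[
\lambda_i=u/w^{i-1},\qquad\kappa_i=w^i/u,\qquad i=1,\dots,\ell.
\]
In each chart, $w=\lambda_i\kappa_i$ and $\dd\lambda_i\wedge\dd\kappa_i=\ell\,\dd x\wedge\dd y$. The exceptional curve $C_i$, for $1\leq i<\ell$, is given by $\lambda_i=0$ in chart $i$ and by $\kappa_{i+1}=0$ in chart $i+1$. Invariant holomorphic forms on $\C^2$ extend holomorphically to $\Xt$, and every holomorphic form on $\Xt$ arises in this way. We denote this extension by $\pi^*$, set $\Ft=\pi^*f$, and continue to write $\Omega$ for $\pi^*\Omega$.

By the equivariant Morse lemma, there are local coordinates at the origin, transforming in the same way as $x$ and $y$, in which $f$ is the product of the coordinates. The change of coordinates lifts to the resolution. Near the exceptional locus, we may therefore use charts as above in which $\Ft=\lambda_i\kappa_i$. So $\Ft$ is Morse, as in \cite{Habermann}. It has one critical point for each orbit of non-zero critical points of $f$. It also has $\ell$ critical points $p_1,\dots,p_\ell$ of value zero, the origins of these charts. Put $e_{p_i}=\dd\lambda_i\wedge\dd\kappa_i$, and define
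\[
\eta_i=e_{p_{i+1}}-e_{p_i},\qquad \widetilde V=\pi^*(V^f)^{\Gc}\oplus\operatorname{span}(\eta_1,\dots,\eta_{\ell-1})\subseteq\BB(\Ft).
\]
We will see in Lemma \ref{LemSpan} that $\eta_i$ is the cycle class of $C_i$.

\begin{lem}\label{LemGood}
The subspace $\widetilde V$ is a good basis, and its two summands are orthogonal. The map $\pi^*$ commutes with $\mu$ and multiplies $K$ by $1/\ell$. Moreover, $\mu(\eta_i)=0$.
\end{lem}
\begin{proof}
The map $\pi^*$ is well defined on invariant classes, because a primitive of an invariant exact form can be averaged. It commutes with $\nabla_{z\partial_z}$. An invariant class with component $c(z)e_0$ at the origin is sent to a class with component $c(z)e_{p_i}/\ell$ at each $p_i$. Such a class is orthogonal to the $\eta_i$. The contribution of the origin to $K$ is multiplied by $\ell\cdot\ell^{-2}$. The same factor occurs at the other critical points, where an orbit of $\ell$ points is replaced by a single point. Finally, $K(\eta_i,\eta_j)$ is constant, and $\nabla_{z\partial_z}\eta_i=\eta_i$ because $\Ft(p_i)=0$.
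\end{proof}

\subsection{Matching the two theories}
\begin{thm}[Theorem \ref{ThmCurves}(i)]\label{ThmPartOne}
The CohFT $\Lambda^\tau$ is isomorphic to the Saito--Givental theory of $(\Xt,\Ft,\widetilde V,\sqrt\ell\,\Omega)$.
\end{thm}
\begin{proof}
Define a map from $H_G$ to the functions on the critical set of $\Ft$ as follows. Send $\phi\in\Jac(f)^{\Gc}$ to $\pi^*\phi$. Send $b_g$ to the function which equals $g^i$ at $p_i$ and vanishes at the other critical points. By Proposition \ref{PropAlgebra}, this is an isomorphism of algebras. In particular, the quantum product at $\tau$ is semisimple.

The form $\Omega$ has the same component at each $p_i$. The $b_g$ with $g\neq1$ therefore correspond to a basis of the span of the $\eta_i$. On both sides, these vectors are orthogonal to the unit and are killed by $\mu$. On the untwisted part, the pairings and the operators $\mu$ agree by Lemma \ref{LemGood}. The pairing on a Frobenius algebra is determined by pairing with the unit, so our map is an isomorphism of Frobenius algebras. It also preserves $\mu$, and it sends the Euler vector to $\Ft$. Both theories are then obtained from the same topological field theory by the solution of the same equation \eqref{Rmatrix}, by Theorem \ref{ThmTeleman}.
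\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
A non-degenerate polynomial $W$ in two variables contains a monomial $x^a$ or $x^ay$, and a monomial $y^b$ or $xy^b$, with $a,b\geq2$. The sum $\w$ of these monomials is invertible and $G$-invariant, and it has the same weights as $W$. If $\w=x^ay+y^2$, replace it by $x^{2a}+y^2$, which has the same properties, and similarly with the variables interchanged. Then \eqref{star} holds. The non-degenerate $G$-invariant polynomials with these weights form a Zariski open subset of a vector space. By (A6), the theories of $(W,G)$ and $(\w,G)$ therefore agree. Now apply Theorem \ref{ThmPartOne} if $\ell\geq2$, and Theorem \ref{ThmHLSW} if $\ell=1$.
\end{proof}

\section{Mirror symmetry and deformations}\label{SecDef}
It remains to realise the twisted directions geometrically. For $r\in\C^\ell$ with $\sum_ir_i=0$, the surface $Y_r$ is covered by $\ell$ copies of $\C^2$, with
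\[
w=r_i+\lambda_i\kappa_i,\qquad u=\lambda_i\prod_{j<i}(w-r_j),\qquad v=\kappa_i\prod_{j>i}(w-r_j).
\]
This is the simultaneous resolution of the $A_{\ell-1}$ singularity, and $Y_0=\Xt$. The forms $\dd\lambda_i\wedge\dd\kappa_i=\dd u\wedge\dd w/u$ glue, so $\sqrt\ell\,\Omega$ extends to a volume form $\Omega_r$ on each $Y_r$.

Write every invariant monomial as $u^aw^c$ or $v^bw^c$. The invariant unfolding of $\wc$ then becomes a function $F_{s,r}$ on $Y_r$. This family is homogeneous if each $r_i$ is given the weight of $w$. Let $S$ be its parameter space, with base point corresponding to $(\Xt,\Ft)$. Let $S_+\subseteq S$ be the subspace on which the parameters of non-positive weight vanish. It contains the line $L$ given by $F_\eps$ and $r=0$.

Over $S_+$, consider the second relative hypercohomology of the twisted de Rham complex $(\Omega^\bullet[z],z\dd+\dd F_{s,r}\wedge)$. It is graded and is preserved by the Gauss--Manin operators $z\nabla$. Localising a class at the critical points is compatible with these operators. Classes over $S_+$ restrict to classes in
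\[
\mathbb H=\mathbb H^2\big(\Xt,(\Omega^\bullet[\eps,z],z\dd+\dd F_\eps\wedge)\big).
\]

\begin{lem}\label{LemSpan}
The $\C[\eps,z]$-module $\mathbb H$ is spanned by $\pi^*V_\eps^{\Gc}$ and by classes $[C_1],\dots,[C_{\ell-1}]$ of weight $1$. At $\eps=1$, the class $[C_i]$ localises to $\eta_i$.
\end{lem}
\begin{proof}
We have $H^q(\Xt,\Omega^p)=0$ for $q\geq1$, except that $H^1(\Xt,\Omega^1)$ has a basis given by the Chern classes of the $C_i$ \cite{BurnsWahl}. The spectral sequence therefore gives an exact sequence
\[
H^0(\Xt,\Omega^2)[\eps,z]\longrightarrow\mathbb H\longrightarrow H^1(\Xt,\Omega^1)[\eps,z].
\]
The image of the first map is spanned by $\pi^*V_\eps^{\Gc}$. This is because $V_\eps$ is a basis of the Brieskorn lattice of $F_\eps$ over $\C[\eps,z]$, and invariant one-forms extend to $\Xt$.

Choose local equations $h_\alpha$ for $C_i$. The forms $\dd F_\eps\wedge\dd\log h_\alpha$ are regular, because $F_\eps$ vanishes on $C_i$. Together with the forms $\dd\log(h_\alpha/h_\beta)$, taken with the appropriate sign, they give a \v Cech cocycle. Its class $[C_i]$ has weight $1$ and lifts the Chern class of $C_i$ up to sign. This proves the first claim.

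The localisation of $[C_i]$ at a critical point is $\dd\Ft\wedge\dd\log h$, for any local equation $h$ of $C_i$. Indeed, multiplying $h$ by $e^k$ changes this form by $(z\dd+\dd\Ft\wedge)\dd k$. The localisation thus vanishes away from $C_i$. In the Morse charts, it equals $-e_{p_i}$ at $p_i$ and $e_{p_{i+1}}$ at $p_{i+1}$.
\end{proof}

\begin{thm}[Theorem \ref{ThmCurves}(ii)]
The critical values of $F_{s,r}$ are coordinates on $S$ at the base point. The $\widetilde V$-normalised primitive form defines a Frobenius structure on the formal neighbourhood of this point, isomorphic to that of $(\w,G)$ at $\tau$. On $S_+$, this primitive form is equal to $\Omega_r$.
\end{thm}
\begin{proof}
Let $\partial$ be a tangent vector at the base point. Modulo $z$, the component of $z\nabla_\partial\Omega_r$ at a critical point is $\Omega_r$ times the derivative of the corresponding critical value. For the first claim, it is therefore enough to show that these classes span $\BB(\Ft)/z\BB(\Ft)$. The directions $s_a$ give the classes $\phi_a\Omega_0$, which span the image of $\pi^*(V^f)^{\Gc}$. For a direction in $r$, the image of $z\nabla_\partial\Omega_r$ in $H^1(\Xt,\Omega^1)$ is, up to sign, the contraction of the Kodaira--Spencer class with $\Omega_0$. The Kodaira--Spencer map of the simultaneous resolution is an isomorphism onto $H^1(\Xt,T_{\Xt})$ \cite{BurnsWahl}. By Lemma \ref{LemSpan}, these directions supply the $\eta_i$ modulo the previous classes. The dimension of $S$ is the number of critical points, so the first claim follows. The second claim is then the genus zero part of Theorem \ref{ThmPartOne}, by Section \ref{SubsecGivental}.

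For the last claim, we check that $\Omega_r$ is $\widetilde V$-normalised on $S_+$. Take an iterated covariant derivative of $\Omega_r$, of positive order, in coordinate directions of $S_+$, and restrict it to $L$. The result is a homogeneous element of $\mathbb H[z^{-1}]$ of weight less than $\wt\Omega$. The generators in Lemma \ref{LemSpan} all have weight at least $\wt\Omega$, since $\wt\Omega=\wt x+\wt y\leq1$. Both $\eps$ and $z$ have positive weight, so only negative powers of $z$ occur when the derivative is expressed in these generators. At $\eps=1$ it therefore lies in $z^{-1}\widetilde V[z^{-1}]$. By uniqueness of normalised sections, $\Omega_r$ is the restriction of the primitive form to $S_+$.
\end{proof}

\end{document}
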